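\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}

\title[A minimal homeomorphism of a contractible space]{Constructing a minimal homeomorphism on a contractible space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite, contractible, compact metric space of finite covering dimension which carries a minimal, uniquely ergodic homeomorphism. Deeley, Putnam and Strung found such homeomorphisms on spaces with the cohomology of a point. Our space has the homotopy type of a point, so only the failure of local contractibility keeps it out of reach of the Lefschetz--Hopf theorem. It follows that the Jiang--Su algebra is the $\mathrm{C}^*$-algebra of a minimal \'etale equivalence relation on a contractible space, and that every connected finite CW complex is homotopy equivalent to a compact metric space with a minimal homeomorphism.
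\end{abstract}

\maketitle

\section{Introduction}

The topology of a compact space limits the recurrence that its homeomorphisms can display, and attempts to locate those limits have supplied both topology and dynamics with many of their standard examples. Operator algebras give a further reason to look. A minimal homeomorphism produces simple $\mathrm{C}^*$-algebras whose $K$-theory is computed from the underlying space, so each new minimal space is a new source of models for the classification programme.

The oldest limits come from fixed point theory. A finite-dimensional compact metric space which is contractible and locally contractible is an absolute retract \cite{Bor2}, and all of its self-maps have fixed points. More generally, a homeomorphism of a finite complex with nonzero Euler characteristic has a periodic point \cite{Ful}. On the positive side are the minimal diffeomorphisms of odd spheres due to Fathi and Herman \cite{FH} and the skew products of Glasner and Weiss \cite{GW}.

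Deeley, Putnam and Strung showed that cohomology alone is no obstruction \cite{DPS1}. They built minimal homeomorphisms on infinite spaces with the \v{C}ech cohomology and $K$-theory of a point, and used them to present the Jiang--Su algebra $\mathcal Z$ of \cite{JS} by an equivalence relation. Later they realised all finitely generated cohomology and $K$-theory \cite{DPS2}. There are now groupoid models for all classifiable $\mathrm{C}^*$-algebras \cite{Li, IR}, and the point-like systems have been used to write $\mathcal Z$ as a crossed product \cite{CHS}. The point-like spaces are inverse limits of contractible spaces. Contractibility does not pass to inverse limits, however, and \cite[end of Section 1]{DPS1} gives a reason to expect that these spaces are not contractible.

This leaves the question of whether homotopy succeeds where cohomology fails: can an infinite contractible compact metric space be minimal? Kinoshita found a contractible continuum with a fixed-point-free map \cite{Kin}; see also \cite{Bing}. His map is neither invertible nor minimal. Following Bellamy \cite{Bel}, Minc found a homeomorphism of a tree-like continuum without periodic points \cite{Min}, but such a continuum cannot be contractible. The noncompact counterpart of the question, Ulam's problem for Euclidean spaces, is treated in \cite{Ulam}. To our knowledge the compact case was open in every dimension, finite or infinite. We answer it.

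\begin{theorem}\label{main}
There is an infinite, contractible, compact metric space $Z$ of finite covering dimension which admits a minimal, uniquely ergodic homeomorphism.
\end{theorem}

The proof gives $\dim Z\le 26$. This is larger than the smallest dimension reached in \cite{DPS1}, and we do not determine the least possible value.

The space $Z$ is an inverse limit of vertex spaces of topological graphs, whose paths approximate the orbits to be constructed. In each graph the future of a path can be deformed to a standard future without moving the past, and the past can be deformed in the same way without moving the future. These deformations assemble into a contraction of $Z$. To obtain minimality we make the standard futures run through a prescribed closed path at regular intervals. Forcing prescribed blocks is a familiar way to build strictly ergodic subshifts \cite{HK}. The difficulty here is that the standard futures are the orbits of a self-map of a contractible space, and if that space were a polyhedron one of them would be constant. We therefore use a variant of Kinoshita's example as a clock. The dimension stays bounded because new material is attached only over sets of bounded dimension.

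In Section~\ref{construct} we build the system and prove Theorem~\ref{main}. In Section~\ref{JiangSu} we deduce that $\mathcal Z$ has a presentation over a contractible space. Section~\ref{types} treats other homotopy types and other groups, and Section~\ref{outlook} lists some questions which remain.

\section{Constructing the system}\label{construct}

Until the inverse limit is taken, all spaces are compact subsets of Euclidean spaces. We keep track of dimension as follows. A map is \emph{tame} if its domain is a countable union of sets on each of which it is Lipschitz. A set is \emph{$k$-small} if it lies in a countable union of Lipschitz images of subsets of $\R^k$. Compositions, products and finite gluings of tame maps are tame. Tame images and countable unions of $k$-small sets are $k$-small, and the product of a $k$-small set with an $l$-small set is $(k+l)$-small. A compact $k$-small set has Hausdorff dimension at most $k$, and hence covering dimension at most $k$ \cite[Chapter VII]{HW}. \emph{All maps and homotopies below are required to be continuous and tame.}

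We will often attach intervals. Given $\phi:C\to Y$ and $\ell:C\to[0,\infty)$, the space obtained by gluing $\{c\}\times[0,\ell(c)]$ to $Y$ along $(c,0)\sim\phi(c)$, for all $c$, is embedded in Euclidean space by
\[
y\mapsto(y,0,0),\qquad (c,r)\mapsto(\phi(c),rc,r).
\]
Off $Y$ the coordinates $c$, $r$ and $r/\ell(c)$ are tame. So a continuous map given by tame formulas in these coordinates is tame. This accounts for the tameness of all the maps that we define on such spaces.

The next notion is a strong form of one due to Dold \cite{Dol}.

\begin{definition}
A map $p:E\to Y$ \emph{shrinks onto} a section $\sigma$ if there is a homotopy $H_r:E\to E$, $0\le r\le1$, with
\[
H_0=\id,\qquad H_1=\sigma p,\qquad pH_r=p,\qquad H_r\sigma=\sigma .
\]
We then call $p$ \emph{shrinkable}.
\end{definition}

A composition of shrinkable maps is shrinkable. The condition $H_r\sigma=\sigma$ may be lost when the section is changed, but it can be restored by attaching intervals.

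\begin{lemma}\label{whisker}
Suppose that $p:E\to Y$ shrinks onto $\sigma_0$. Let $\sigma_1$ be a section, and let $\kappa:Y\to[0,\infty)$ vanish only at points where $\sigma_1=\sigma_0$. Form $\hat E$ by attaching an interval of length $\kappa(y)$ at $\sigma_1(y)$ for each $y$, and extend $p$ to be constant on these intervals. Then $p:\hat E\to Y$ shrinks onto the section given by their free ends.
\end{lemma}

\begin{proof}
Define $\Lambda_y:[-1,1]\to\hat E$ as follows. For $a\le 0$ put $\Lambda_y(a)=H_{-a}\sigma_1(y)$. For $a\ge0$ let $\Lambda_y(a)$ be the point at height $a\kappa(y)$ on the interval attached at $\sigma_1(y)$. Note that $\Lambda_y$ is constant when $\kappa(y)=0$. First deform $\hat E$ by
\[
e\mapsto H_r(e)\quad(e\in E),\qquad \Lambda_y(a)\mapsto\Lambda_y(a-r(1-a))\quad(0\le a\le1).
\]
These formulas agree where they overlap. At $r=1$ they send $e$ to $\Lambda_{p(e)}(-1)$ and $\Lambda_y(a)$ to $\Lambda_y(2a-1)$. Now move the arguments $-1$ and $2a-1$ linearly to $1$. Both deformations preserve $p$ and fix $\Lambda_y(1)$.
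\end{proof}

Our clock is Kinoshita's space \cite{Kin} with an arc attached.

\begin{lemma}\label{clock}
There are a $2$-small space $K$, a point $k_0\in K$, a compact set $K_0\subset K-\{k_0\}$ and a homotopy $g_\lambda:K\to K$, $0\le\lambda\le1$, satisfying the following.
\begin{enumerate}
\item The map $K\to\{k_0\}$ shrinks onto the inclusion of $k_0$.
\item We have $g_0(k_0)=k_0$ and $g_1(K)\subset K_0$. On $K_0$ all the $g_\lambda$ agree with a single map $g:K_0\to K_0$.
\item For every integer $T\ge 2$ and every $\epsilon>0$ there is $h:K\to[0,1]$, with support $L\subset K_0$, such that $g^j(L)\cap L=\emptyset$ for $0<j<T$, and such that on every sufficiently long orbit segment of $g$ we have $h=1$ at a proportion at least $(1-\epsilon)/T$ of the times.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le\rho\le\infty$, write $(\rho,\theta,z)$ for the point $\big(\frac{\rho}{1+\rho}e^{2\pi i\theta},z\big)$ of $\mathbb C\times\R$. Let $K_0$ be the union of the disc $\{z=0\}$, the spiral sheet $\{\theta=\rho<\infty,\ 0\le z\le1\}$ and the cylinder $\{\rho=\infty,\ 0\le z\le 1\}$. Let $K$ be the union of $K_0$ with the segment $\{\rho=0,\ -1\le z\le0\}$, and let $k_0$ be the lower end of this segment. The space $K$ is compact and $2$-small. For (i), lower $K_0$ vertically onto the disc, contract the disc radially, and slide down the segment.

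Fix an irrational $\alpha\in(0,1)$. On $K_0$ put $b=\alpha(2z-1)$ and
\[
g(\rho,\theta,z)=\begin{cases}(\rho+b,\ \theta+b,\ \min\{1,2z\}), & \rho+b\ge0,\\ (0,\ 0,\ \min\{1,2z-\rho-b\}), & \rho+b\le 0.\end{cases}
\]
We take $\theta=0$ on the axis. The angle is then continuous on $K_0$ except at the centre of the disc, near which the second formula applies. So $g$ is continuous. It maps $K_0$ to itself, and it is Lipschitz on the cylinder and on each part of the disc or the sheet where $\rho$ is bounded. Put $g_\lambda=g$ on $K_0$, and on the segment put
\[
g_\lambda(0,0,z)=\big(0,\ 0,\ \max\{\lambda-1,(1+\alpha)z+\alpha\}\big).
\]
This gives (ii).

The boundary circles $C_0$ and $C_1$ of the cylinder, at heights $0$ and $1$, are rotated by $-\alpha$ and $\alpha$. A point with $z=0$ and $\rho<\infty$ moves inwards until $z$ becomes positive. Once $z>0$, it reaches $1$ after finitely many steps, and from then on $\rho$ increases by $\alpha$ at each step. So every orbit outside $C_0$ approaches $C_1$, and every $g$-invariant probability measure is a convex combination of the Lebesgue measures on the two circles.By Rokhlin's lemma there is a compact set $A\subset C_0\cup C_1$, of measure greater than $(1-\epsilon)/T$ in each circle, with $g^j(A)\cap A=\emptyset$ for $0<j<T$. A small closed neighbourhood of $A$ has the same disjointness property. Choose a Lipschitz $h$, supported in it and equal to $1$ near $A$. Limits of empirical measures along longer and longer orbit segments are invariant, so they give the interior of $\{h=1\}$ measure greater than $(1-\epsilon)/T$. This proves (iii).
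\end{proof}

A \emph{graph} $G$ consists of a space $Y$ of vertices, a space $E$ of edges, and source and target maps $s,t:E\to Y$. A \emph{path} of length $n$ is a sequence of $n$ composable edges, and a vertex is a path of length $0$.

\begin{definition}
A graph is \emph{regular} if it satisfies the following.
\begin{itemize}
\item[(G1)] The maps $s$ and $t$ shrink onto sections $\sigma^+$ and $\sigma^-$. We write $F=t\sigma^+$ and $B=s\sigma^-$.
\item[(G2)] For some $M\geq 1$ there is a map $\mu$ assigning to each $(y,y')\in Y\times Y$ a path of length $M$ from $y$ to $y'$.
\item[(G3)] The space $E$ is $26$-small. For every $k$-small $C$ and every $\phi:C\to Y$, the sets $\{(c,e): s(e)=\phi(c)\}$ and $\{(c,e):t(e)=\phi(c)\}$ are $(k+10)$-small.
\item[(G4)] We have $E\subset Y\times Y$, with $s$ and $t$ the projections. There are open sets $O^+,O^-\subset Y$, with $5$-small closures, such that every forward orbit of $F$ meets $O^+$ and every forward orbit of $B$ meets $O^-$.
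\end{itemize}
\end{definition}

In a graph satisfying (G1), we call the edges $\sigma^+(y)$ \emph{forward} and the edges $\sigma^-(y)$ \emph{backward}. A forward path of given length is determined by its initial vertex, and a backward path by its terminal vertex. The letter $H$ will denote the homotopy which shrinks $s$. The definition is symmetric under reversal of all edges, and so we often treat only the forward case.

The complete graph on $Y=[0,1]$ is regular: take $E=[0,1]^2$, $F=B=0$ and $O^\pm=Y$.

Suppose that an open set $O$ meets every forward orbit of a self-map $F$ of $Y$. By compactness there are $R\geq 1$ and a compact subset of $O$ which every orbit meets at one of the times $0,\dots,R$. We call
\[
V=\bigcup_{j=0}^R F^j(\overline O)
\]
a \emph{trap} of $O$. It is compact, it contains $F^R(Y)$, it satisfies $F(V)\subset V$, and it is $k$-small if $\overline O$ is.

Given a closed path $u$ of length $|u|\ge1$, we say that a path is \emph{$\delta$-filled} by $u$ if it contains non-overlapping copies of $u$ whose total length is at least $\delta$ times its own.

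We now fix a regular graph $G$, a closed path $u$ in $G$ and $0<\epsilon<1/4$. Our goal is Proposition~\ref{step}, which provides a regular graph over $G$ all of whose long paths are almost filled by $u$. We begin by modifying the map $F$.

Let $V$ be a trap of $O^+$, with constant $R$. Choose $\chi:Y\to[0,1]$, vanishing outside $O^+$, such that every $F$-orbit meets $\{\chi=1\}$ at one of the times $0,\dots,R$. Choose $m\geq 1$ so large that $T=R+M+m|u|$ satisfies $R+M<\epsilon T$. For $y\in Y$, let $\gamma(y)$ be the path of length $T$ which starts with $R$ forward edges from $y$, continues by $\mu$ to the initial vertex of $u$, and then runs $m$ times around $u$.

Let $W_0$ be the set of vertices $t(H_re)$, where $0\le r\le 1$ and $e$ is one of the last $T-R$ edges of some $\gamma(y)$. These edges are functions of $F^R(y)\in V$, so $W_0$ is $6$-small. Hence
\[
W=V\cup\bigcup_{j=0}^RF^j(W_0)
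\]
is compact and $6$-small, and $F(W)\subset W$. Since $H_r$ fixes forward edges,
\begin{equation}\label{W}
t(H_re)\in W\quad\text{whenever $y\in W$ and $e$ is an edge of $\gamma(y)$.}
\end{equation}
In particular, all vertices of such a path $\gamma(y)$ lie in $W$.

Take $h$ and $L$ from Lemma~\ref{clock} for this $T$ and $\epsilon$. For $0\le j<T$, let $Q_j$ be the set of paths obtained by deleting the first $j$ edges from $\gamma(y)$, for $y\in W$, and put
\[
S_j=Q_j\times g^j(L)\times[0,T-j].
\]
Define $Y^+$ by starting with
\[
(Y\times\{k_0\})\cup(W\times K),
\]
which we call the \emph{base}, and attaching $S_1,\dots,S_{T-1}$ along $(q,k,0)\sim(y,k)$, where $y$ is the initial vertex of $q$. We identify $Y$ with $Y\times\{k_0\}$. One should think of $(q,k,\tau)$ as an instruction to follow $q$ for a further time $\tau$, issued when the clock reads $k$. Let $\pi:Y^+\to Y$ send $(y,k)$ to $y$ and $(q,k,\tau)$ to the initial vertex of $q$.

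For $(q,k,\tau)\in S_j$ with $0\le j<T$, write $q=eq'$, where $e$ is an edge, and put
\[
\Phi(q,k,\tau)=\begin{cases}\big(t(H_{1-\tau}e),\ g(k)\big), & \tau\le1,\\ (q',\ g(k),\ \tau-1)\in S_{j+1}, & \tau>1.\end{cases}
\]
By \eqref{W} this is a map into $Y^+$, and it is continuous at $\tau=1$. Define $F^+:Y^+\to Y^+$ to be $\Phi$ on $S_1,\dots,S_{T-1}$, and on the base put
\[
F^+(y,k)=\begin{cases}\Phi\big(\gamma(y),k,Th(k)\big), & k\in L,\\ \big(F(y),\ g_{\chi(y)}(k)\big), & k\notin L.\end{cases}
\]
The two formulas agree when $k\in L$ and $h(k)=0$. The definitions also agree at the attaching points $(q,k,0)$, since there $k\notin L$ and both give $(F(y),g(k))$. If $y\notin W$, then $k=k_0$ and $\chi(y)=0$, so $F^+(y)=F(y)$. Thus $F^+$ is well defined and continuous.

\begin{lemma}\label{steer}
The following hold.
\begin{enumerate}
\item The map $\pi$ shrinks onto the inclusion of $Y$, and $(\pi x,\pi F^+x)\in E$ for all $x\in Y^+$.
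\item The set $D^+=(W\times K)\cup S_1\cup\dots\cup S_{T-1}$ is $9$-small. Its complement lies in $Y$, and there $F^+=F$.
\item There is an open set $U^+\subset Y^+$, with $3$-small closure, which meets every forward orbit of $F^+$. Forward orbits starting in $\overline{U^+}$ never meet $Y$.
\item The image under $\pi$ of every sufficiently long orbit segment of $F^+$ is a path which is $(1-2\epsilon)$-filled by $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), decrease $\tau$ to $0$ and then contract $K$. The second assertion follows from the formulas, because $H_r$ preserves sources. For (ii), each $Q_j$ is an image of $W$, so $S_j$ is $(6+2+1)$-small.

Let $U^+$ be the part of $S_{T-1}$ where $\tau>0$. It is open. Its closure is $3$-small, because $Q_{T-1}$ consists only of the last edge of $u$.

Consider any orbit of $F^+$. While its clock coordinate $k$ is outside $K_0$, it lies in the base and its $Y$-coordinate follows $F$. By the choice of $\chi$, the clock coordinate enters $K_0$ within $R+1$ steps. After that it stays in $K_0$ and evolves by $g$. In particular the orbit does not return to $Y$.

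At a time when $h(k)=1$ the point lies in the base, since $g^j(L)\cap L=\emptyset$ for $0<j<T$. Call it $(y,k)$. During the next $T$ steps the orbit passes through $S_1,\dots,S_{T-1}$ with $\tau=T-1,\dots,1$, and it projects to $\gamma(y)$. Thus it meets $U^+$, which proves (iii). These passages do not overlap, and each is $(1-\epsilon)$-filled by $u$. Now (iv) follows from Lemma~\ref{clock}(iii), since $(1-\epsilon)^2>1-2\epsilon$.
\end{proof}

Applying the same construction with all edges reversed gives $Y^-$, a self-map $B^-$, and sets $D^-$ and $U^-$. Let $\hat Y$ be the union of $Y^+$ and $Y^-$, glued along $Y$. It has a shrinkable projection $\pi:\hat Y\to Y$. Let $\hat F$ equal $F^+$ on $Y^+$ and $F^+\pi$ on $Y^-$. Define $\hat B$ symmetrically. Put
\[
E_0=\{(x,x')\in\hat Y\times\hat Y:(\pi x,\pi x')\in E\}.
\]
For each $x\in \hat Y$, attach to $E_0$
\begin{itemize}
\item a \emph{forward interval}, of length $|\hat Fx-F\pi x|$, at the edge $(x,\hat Fx)$, and
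\item a \emph{backward interval}, of length $|\hat Bx-B\pi x|$, at the edge $(\hat Bx,x)$.
\end{itemize}
Call the result $\hat E$. Let the source and target maps be constant along the intervals. This defines a graph $\hat G$, and $\pi$ carries its paths to paths of $G$.

\begin{lemma}\label{hat}
The graph $\hat G$ satisfies \textup{(G1)}, \textup{(G2)} and \textup{(G3)}. Its forward and backward edges are the free ends of the forward and backward intervals, and its connecting paths $\mu$ have length $M$ and lie in $E_0$. There is $n_0$ such that every forward or backward path of length at least $n_0$ projects to a path which is $(1-3\epsilon)$-filled by $u$.
\end{lemma}

\begin{proof}
On the union of $E_0$ with the backward intervals, $s$ shrinks onto the section $x\mapsto(x,F\pi x)$. Indeed, collapse the backward intervals, move the target $x'$ to $\pi x'$ by the shrinking of $\pi$, and then move it along $t(H_r(\pi x,\pi x'))$. Lemma~\ref{whisker}, with $\sigma_1(x)=(x,\hat Fx)$, now gives (G1) for $s$. The argument for $t$ is symmetric.

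For (G2), take the path $\mu(\pi x,\pi x')$ in $G$ and replace its end vertices by $x$ and $x'$.

For (G3), put $D=D^+\cup D^-$, which is $9$-small. A forward interval of positive length has its source in $D$, and a backward one has its target in $D$. Let $C$ be $k$-small, let $\phi:C\to\hat Y$, and consider the pairs $(c,e)$ with $s(e)=\phi(c)$. There are three cases.
\begin{itemize}
\item If $t(e)\in D$, then $e$ is given by one of finitely many tame functions of $c$, of $t(e)$ and of a height. These pairs form a $(k+10)$-small set.
\item If $e$ lies on a forward interval, then it is a tame function of $c$ and a height. These pairs form a $(k+1)$-small set.
\item Otherwise $e\in E_0$ and $t(e)\in Y$. Then $e$ is a tame function of $c$ and the edge $(\pi\phi(c),t(e))$ of $G$. These pairs form a $(k+10)$-small set by (G3) for $G$.
\end{itemize}
The argument for $t$ is symmetric. Every edge of $\hat G$ lies in $E$ or has an end in $D$, and the edges with an end in $D$ form a $19$-small set by what we have just proved. So $\hat E$ is $26$-small.

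The last assertion follows from Lemma~\ref{steer}(iv) and its reversal, because $\hat F(\hat Y)\subset Y^+$ and $\hat B(\hat Y)\subset Y^-$.
\end{proof}

Only the forward and backward paths of $\hat G$ are under control, so we now discard most of the others. Let $\hat V^+$ be a trap of $U^+$ for $\hat F$, and let $\hat V^-$ be a trap of $U^-$ for $\hat B$, with a common constant $\hat R$. Both are $3$-small. Consider the paths in $\hat G$ which consist of a forward path starting in $\hat V^+$, then a connecting path $\mu$, and then a backward path ending in $\hat V^-$. A \emph{bridge} is any subpath of such a path, possibly a single vertex.

\begin{definition}
A path in $\hat G$ is \emph{admissible} if it has one of the forms
\[
\alpha\,e\,\omega\qquad\text{or}\qquad\alpha\,e\,\beta\,e'\,\omega .
\]
Here $\alpha$ is a backward path, $\beta$ is a bridge and $\omega$ is a forward path, each of any length $\geq 0$. The edges $e$ and $e'$ are arbitrary, and either may be omitted.
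\end{definition}

\begin{lemma}\label{adm}
The following statements hold, as do their reversals.
\begin{enumerate}
\item Subpaths of admissible paths are admissible. Appending a forward path to an admissible path gives an admissible path.
\item If $\xi f$ is admissible, where $f$ is an edge, then so is $\xi\,H_r(f)$ for all $r$.
\item The admissible paths of a given length form a compact, $26$-small set.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), fix a decomposition of $\xi f$. If $f$ belongs to $\omega$, then $H_r(f)=f$. If $f$ is $e'$ or belongs to $\beta$, then $\xi H_r(f)$ has the second form, with $H_r(f)$ in the role of $e'$. If $f$ is $e$ or belongs to $\alpha$, then $\xi$ is a backward path and $\xi H_r(f)$ has the first form.

For (iii), there are finitely many possibilities for the lengths of the pieces. For each of them, the paths of the first form are an image of $\hat E$ or of $\hat Y$. Since the traps are invariant, the bridges of a given length form a finite union of images of $\hat V^+\times\hat V^-$, which is $6$-small. A path of the second form is a function of this parameter and of the edges $e$ and $e'$ adjacent to the bridge. By two applications of (G3), these data range over a compact $(6+10+10)$-small set.
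\end{proof}

\begin{proposition}\label{step}
Let $G$ be a regular graph, $u$ a closed path in $G$ and $0<\epsilon<1/4$. There are a regular graph $G'=(Y',E')$, an integer $n$ and maps $p,p^+,p^-:Y'\to Y$ satisfying the following.
\begin{enumerate}
\item The map $p$ is shrinkable.
\item For every $\xi\in Y'$, the pairs $(p^-\xi,p\xi)$ and $(p\xi,p^+\xi)$ are edges of $G$. For every edge $(\xi,\xi')$ of $G'$, we have $p^+\xi=p\xi'$ and $p^-\xi'=p\xi$.
\item In the image under $p$ of any bi-infinite path of $G'$, every subpath of length $n$ is $(1-4\epsilon)$-filled by $u$.
\end{enumerate}
\end{proposition}

\begin{proof}
An admissible path consists of at most four forward or backward paths, together with at most $M+2$ further edges. By Lemma~\ref{hat}, we may choose an even $n\geq 2$ so large that every admissible path of length $n$ projects to a path which is $(1-4\epsilon)$-filled by $u$.

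Let $Y'$ and $E'$ be the spaces of admissible paths of lengths $n$ and $n+1$. We regard $E'$ as a subset of $Y'\times Y'$ by taking initial and final subpaths. Let $p(\xi)$ be the image under $\pi$ of the middle vertex of $\xi$. Let $p^-(\xi)$ and $p^+(\xi)$ be the images of the preceding and following vertices. Then (ii) and (iii) hold.

For (i), it suffices to shrink the map sending $\xi$ to its middle vertex, because $\pi$ is shrinkable. For $i=n,n-1,\dots,n/2+1$ in turn, deform the $i$th edge by $H_r$, while replacing the later edges by the forward path from its moving target. At the start of each stage the later edges are already forward, so these homotopies can be concatenated. The paths stay admissible by Lemma~\ref{adm}. Then treat the first half of the path symmetrically. The result is the path through the same middle vertex whose first half is backward and whose second half is forward. Paths of this kind are fixed throughout.

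It remains to check that $G'$ is regular.

(G1). By Lemma~\ref{adm}, the homotopy $\xi f\mapsto\xi H_r(f)$ shrinks the source map onto the section which appends a forward edge. The target map is symmetric. The resulting map $F'$ appends a forward edge and deletes the first edge.

(G2). Given $\xi,\xi'\in Y'$, form the path $\xi\,\omega\,\mu\,\alpha\,\xi'$ in $\hat G$. Here $\omega$ is forward and $\alpha$ is backward, both have length $\hat R+n+1$, and $\mu$ connects them. A subpath of length $n+1$ which contains an edge of $\mu$ is a bridge. Any other is a subpath of $\xi\omega$ or of $\alpha\xi'$. So all of them are admissible. They form a path from $\xi$ to $\xi'$ in $G'$, which has fixed length and depends continuously on $(\xi,\xi')$.

(G3). The space $E'$ is $26$-small by Lemma~\ref{adm}. An edge of $G'$ is determined by its source together with one edge of $\hat G$ issuing from the terminal vertex of that source. So the second condition is inherited from $\hat G$.

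(G4). Let $O'$ be the open set of those $\xi\in Y'$ which start in $U^+$ and all of whose edges lie at positive height on forward intervals. Such a path contains no backward edge and no edge of a connecting path. So all but at most two of its edges are free ends of forward intervals. Its vertices form an orbit segment of $\hat F$. Hence $O'$ lies in a finite union of images of $\overline{U^+}\times[0,1]^2$, and its closure is $5$-small.

After $n$ steps, any orbit of $F'$ consists of forward paths. By Lemma~\ref{steer}(iii), one of these starts in $U^+$. For each vertex $x$ of that path we have $\hat Fx\notin Y$, so the forward interval at $x$ has positive length. That path therefore lies in $O'$. The backward case is symmetric.
\end{proof}

We can now define the system. Let $G_1$ be the complete graph on $Y_1=[0,1]$. Suppose that we have regular graphs $G_1,\dots,G_m$ and shrinkable maps $p_l:Y_{l+1}\to Y_l$ for $l<m$. These maps are surjective. So by (G2) there is a closed path $u_m$ in $G_m$ whose vertices project to a $1/m$-dense subset of $Y_l$ for every $l\le m$. Apply Proposition~\ref{step} to $G_m$ and $u_m$, with $\epsilon=1/(8m)$, to obtain $G_{m+1}$, an integer $n_m$ and maps $p_m$, $p_m^+$, $p_m^-$.

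\begin{definition}
Let $Z$ be the inverse limit of
\[
Y_1\xleftarrow{\ p_1\ }Y_2\xleftarrow{\ p_2\ }Y_3\xleftarrow{\ \ \ }\cdots .
\]
For $z=(z_m)_m\in Z$, put $\zeta(z)_m=p_m^+(z_{m+1})$.
\end{definition}

\begin{lemma}\label{homeo}
The map $\zeta$ is a homeomorphism of $Z$, and $(z_m,\zeta(z)_m)$ is an edge of $G_m$ for all $z$ and $m$.
\end{lemma}

\begin{proof}
We use Proposition~\ref{step}(ii). The first half of it shows that $(z_m,\zeta(z)_m)$ is an edge. The second half, applied to the edge $(z_{m+1},\zeta(z)_{m+1})$, gives
\[
p_m(\zeta(z)_{m+1})=\zeta(z)_m,\qquad p_m^-(\zeta(z)_{m+1})=z_m .
\]
So $\zeta$ maps $Z$ to itself. By symmetry so does $z\mapsto(p_m^-(z_{m+1}))_m$, and the two maps are mutually inverse.
\end{proof}

\begin{theorem}\label{contr}
The space $Z$ is an infinite, contractible, compact metric space of covering dimension at most $26$.
\end{theorem}

\begin{proof}
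It maps onto $[0,1]$. Each $Y_m$ is an image of $E_m$ and so has dimension at most $26$. The same bound holds for the inverse limit.

Let $p_m$ shrink onto $i_m$ by the homotopy $H^m$. Define $j_m:Y_m\to Z$ by using the maps $p_l$ for the coordinates below $m$ and the sections $i_l$ for those above. Then $j_{m+1}i_m=j_m$. The homotopy
\[
(z,r)\mapsto j_{m+1}\big(H^m_r(z_{m+1})\big)
\]
runs from $z\mapsto j_{m+1}(z_{m+1})$ to $z\mapsto j_m(z_m)$, and it does not change the first $m$ coordinates. Perform it during the time interval $[1/(m+1),1/m]$, for each $m$, and take the identity at time $0$. At times at most $1/m$ the first $m$ coordinates are unchanged, so the resulting homotopy is continuous at time $0$. It ends at $z\mapsto j_1(z_1)$, which factors through $[0,1]$.
\end{proof}

\begin{theorem}\label{min}
The homeomorphism $\zeta$ is minimal and uniquely ergodic.
\end{theorem}

\begin{proof}
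By Lemma~\ref{homeo}, an orbit of $\zeta$ gives a bi-infinite path in every $G_m$. By Proposition~\ref{step}(iii), each of its subpaths of length $n_m$ is $(1-\frac1{2m})$-filled by $u_m$. In particular it contains $u_m$. So the orbit has dense image in every $Y_l$, and $\zeta$ is minimal.

Let $f$ be a continuous function on $Z$ which depends only on $z_l$. For $m\ge l$, regard $f$ as a function on $Y_m$, and let $a_m$ be its average along $u_m$. Every ergodic average of $f$ of length $n_m$ is within $\|f\|_\infty/m$ of $a_m$. Hence $\int f\,d\nu=\lim_m a_m$ for every invariant probability measure $\nu$. Such functions are dense in $C(Z)$, so $\nu$ is unique.
\end{proof}

Theorems~\ref{contr} and \ref{min} together prove Theorem~\ref{main}.

\section{A contractible presentation of the Jiang--Su algebra}\label{JiangSu}

Fix $z\in Z$. Let $\mathcal E_z$ be the orbit equivalence relation of $\zeta$ with the orbit of $z$ divided into the two classes $\{\zeta^n(z):n\le0\}$ and $\{\zeta^n(z):n>0\}$. This is a minimal \'etale equivalence relation \cite[Section 2]{DPS1}. We need the following result.

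\begin{proposition}[{\cite[Proposition 2.8]{DPS1}}]\label{DPS}
Let $\zeta$ be a minimal, uniquely ergodic homeomorphism of an infinite, finite-dimensional, compact metrizable space $Z$ with $K^0(Z)\cong\mathbb Z$ and $K^1(Z)=0$. Then $\mathrm C^*(\mathcal E_z)\cong\mathcal Z$ for every $z\in Z$.
\end{proposition}

\begin{theorem}
There is a minimal \'etale equivalence relation $\mathcal E$ on a finite-dimensional, contractible, compact metric space such that $\mathrm C^*(\mathcal E)\cong\mathcal Z$. In particular, $\mathcal Z$ has a Cartan subalgebra with contractible spectrum.
\end{theorem}

\begin{proof}
A contractible space has the $K$-theory of a point. So the system of Theorem~\ref{main} satisfies the hypotheses of Proposition~\ref{DPS}, and we take $\mathcal E=\mathcal E_z$. The algebra $C(Z)$ is a Cartan subalgebra of $\mathrm C^*(\mathcal E_z)$; see \cite[Remark 2.10]{DPS1}.
\end{proof}

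\section{Other homotopy types and other groups}\label{types}

In \cite{DPS2}, a point-like system is multiplied by a second space to obtain minimal spaces with the cohomology and $K$-theory of any connected finite complex. With Theorem~\ref{main} as input, the same argument realises the homotopy type itself.

\begin{corollary}\label{htype}
Every connected finite CW complex $W$ is homotopy equivalent to an infinite compact metric space which admits a minimal homeomorphism. If $W$ is a closed manifold, that space may be taken to be finite-dimensional.
\end{corollary}

\begin{proof}
We use \cite[Theorem 1]{GW}. It states that if $(Z,\zeta)$ is an infinite minimal metric system, and $N$ is a compact metric space on which a path-connected group of homeomorphisms acts minimally, then $Z\times N$ admits a minimal homeomorphism. If $W$ is a closed manifold, take $N=W$. In general take $N=W\times Q$, where $Q$ is the Hilbert cube. This is a compact connected Hilbert cube manifold, and it has the required group of homeomorphisms; see \cite[Section 2]{DPS2}. Since $Z$ is contractible, $Z\times N$ is homotopy equivalent to $W$.
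\end{proof}

For example, the even spheres admit no minimal homeomorphism, but each is homotopy equivalent to a finite-dimensional space which does.

\begin{corollary}
A countable group acts freely on some contractible compact metric space if and only if it is torsion-free.
\end{corollary}

\begin{proof}
By Smith theory, a homeomorphism of prime order of a contractible compact metric space has a fixed point \cite[Section III.7]{Bre}. So torsion is an obstruction.

Conversely, let $\Gamma$ be torsion-free. For $\gamma\neq1$, let $Z_\gamma$ be the space of functions $f:\Gamma\to Z$ with $f(\gamma x)=\zeta(f(x))$ for all $x$, and let $\Gamma$ act on it by right translation. The space $Z_\gamma$ is a countable product of copies of $Z$, so it is contractible. The element $\gamma$ acts on it without fixed points, since $(\gamma f)(1)=\zeta(f(1))\ne f(1)$. Thus $\Gamma$ acts freely on $\prod_{\gamma\ne1}Z_\gamma$.
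\end{proof}

\section{Outlook}\label{outlook}

The bound $26$ comes from a crude count. Dimension one is impossible, because a contractible one-dimensional continuum is a dendroid and so has the fixed point property \cite{Bor1}. Is there an example of dimension two? If contractibility is weakened to trivial shape, can the dimension be one; that is, is there a nondegenerate minimal tree-like continuum? We also do not know whether the spaces in Corollary~\ref{htype} can always be made finite-dimensional.

In another direction, a finite-dimensional example cannot be locally contractible, but that argument does not apply in infinite dimensions. Can an infinite, contractible and locally contractible compact metric space be minimal? Finally, is there an analogue of Theorem~\ref{main} for flows?

\end{document}
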